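\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\hn}{{\mathbb H}^n}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\done}[1]{\nopagebreak\hfill{\tiny\fbox{\ref{#1}}}\par\medskip}

\begin{document}

\title{Non-hyperbolicity of Gromov--Thurston manifolds in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
It is conjectured that a cover of a closed hyperbolic manifold of dimension at least four, branched along a totally geodesic submanifold of codimension two, is never hyperbolic. We prove this in all sufficiently large even dimensions for every cover with connected branch locus, and for a large class of covers with disconnected branch locus. No symmetry is assumed, and the cover need not be regular. We also prove it in every even dimension for regular covers whose local degrees are at least $140$.
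\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented hyperbolic $n$-manifold and let $\Sigma\subset M$ be a non-empty, closed, embedded, totally geodesic submanifold of codimension two. A {\em branched cover} $\pi:Y\to M$ is the completion of a finite connected cover of $M-\Sigma$. It is {\em regular} if that cover is. The manifold $Y$ inherits a hyperbolic cone-metric, with cone angle $2\pi k$ where the local degree is $k$. We always assume that $\pi$ is ramified over each component of $\Sigma$.

These manifolds were introduced by Gromov and Thurston \cite{GT}, who gave them smooth negatively curved metrics. In dimension three they are therefore hyperbolic. In higher dimensions the opposite is expected. The following is one half of a conjecture stated by Hamenst\"adt \cite{Ha}, part of which goes back to a question in \cite{GT}. The other half concerns Einstein metrics.

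\begin{conj}
\label{conjecture}
If $n\geq 4$ then $Y$ has no metric of constant curvature.
\end{conj}

Previous work deals with cyclic covers, mainly when $\Sigma$ bounds in the fixed hypersurface of a reflection of $M$. For a fixed pair $(M,\Sigma)$ of this kind, Gromov and Thurston showed that only finitely many degrees give a hyperbolic manifold. Hamenst\"adt and J\"ackel \cite{HJ} showed that at most one degree divisible by four does, and Hamenst\"adt \cite{Ha} removed the divisibility condition. Fine and Premoselli \cite{FP} found four-dimensional examples carrying non-hyperbolic Einstein metrics, and these satisfy the conjecture by \cite{BCG}. The arguments of \cite{GT,HJ,Ha} apply Mostow rigidity to the symmetries of $Y$. An irregular cover may have none.

To state our result, define the {\em weight} $w_i$ of a component of $\Sigma$ to be the number of points of a generic fiber that are moved by its meridian. Call the cover {\em balanced} if $\max w_i\leq n^{n/20}\min w_i$. Every cover with connected branch locus is balanced. So is every regular cover, every simple cover (one whose meridians act by transpositions), and every cover of degree at most $n^{n/20}$.

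\bigskip
\noindent
{\bf Theorem \ref{main}}
{\em There is an $n_0$ such that if $n\geq n_0$ is even and $Y\to M$ is balanced then $Y$ is not homotopy equivalent to a closed hyperbolic manifold.}
\bigskip

For regular covers of large order a much shorter argument works in all even dimensions, with a bound that is independent of $M$, $\Sigma$ and $n$.

\bigskip
\noindent
{\bf Theorem \ref{regular}}
{\em If $n\geq 4$ is even and $Y\to M$ is regular, with local degree at least $140$ over each component of $\Sigma$, then $Y$ is not homotopy equivalent to a closed hyperbolic manifold.}
\bigskip

These theorems do not give all of Conjecture \ref{conjecture}. We do not treat odd dimensions or unbalanced covers, and for $n<n_0$ we treat only regular covers of large order. We have not computed $n_0$.

Theorem \ref{main} comes from a volume inequality. For a cone-manifold $W$ with singular components $R_j$ and cone angles $\theta_j$ put
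$$L(W)=\frac1{n-1}\sum_j(\theta_j-2\pi)\vol R_j.$$
If $n$ is even, the Gauss--Bonnet theorem says that a hyperbolic manifold homotopy equivalent to $Y$ would have volume $\vol Y+L(Y)$. We show that for large $n$, of either parity, its volume is at most $\vol Y+\frac9{10}L(Y)$. In dimension three an analogous linear bound for drilling was proposed by Bridgeman \cite{Br} and disproved by Agol \cite{Ag}.

The difficulty is that $\Sigma$ may come arbitrarily close to itself. Where it has a definite collar we replace the cone-metric by the Einstein model of \cite{FP}, and a Bochner formula bounds the Jacobian of a barycenter map with the correct constant. We show that the part of $\Sigma$ with no collar is very small. This alone is not enough, since the obvious bound on the Jacobian there is slightly too large to be integrable. What saves us is that disjoint planes of codimension two which nearly meet can be separated using only a bounded number of coordinates. This forces the barycenter map to have very small Jacobian on most of that part.

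The paper is arranged as follows. In \S\ref{background} we recall the barycenter method of Besson, Courtois and Gallot \cite{BCG} in the form we need. In \S\ref{tubes}, which contains most of the work, we study a neighborhood of the branch locus. The Bochner formula is derived in \S\ref{harmonic}. In \S\ref{volumes} we assemble these pieces and prove the two theorems.

\section{Background on barycenters}
\label{background}

The letters $C$ and $c$ denote positive constants that may change from line to line and depend on nothing, in particular not on $n$. Polynomial factors in $n$ are absorbed into $C^n$. We write $\omega_n$ for the volume of the unit $n$-sphere.

\begin{lemma}
\label{GB}
Let $n$ be even. Let $W$ be a branched cover as above, or the underlying space of a closed hyperbolic orbifold whose singular set is a submanifold of codimension two. Then
$$(-1)^{n/2}\frac{\omega_n}2\chi(W)=\vol W+L(W).$$
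\end{lemma}

{\bf Proof.} For a cover of degree $D$ we have $\chi(W)=D\chi(M)-\sum(k_j-1)\chi(R_j)$. For an orbifold we have $\chi^{\rm orb}=\chi(W)-\sum(1-1/k_j)\chi(R_j)$. Apply the Gauss--Bonnet theorem to $M$, or to the orbifold, and to each $R_j$. Then use $\omega_n=2\pi\omega_{n-2}/(n-1)$. \done{GB}

Now let $f:W\to X$ be a map of non-zero degree between closed oriented $n$-manifolds, with $X$ hyperbolic and $n\geq3$. Give $W$ a metric that is bi-Lipschitz to a smooth one. Through $f$ the group $\Gamma=\pi_1(W)$ acts on $\hn$ and on its ideal boundary $S$.

A {\em field} on an open set $U\subset W$ consists of a measure space $(\Omega,\mu)$, a measurable map $\beta:\Omega\to S$, and a locally Lipschitz map $\psi$ from the preimage of $U$ in $\tilde W$ to the unit sphere of $L^2(\Omega)$. We require that the probability measures $\nu_x=\beta_*(\psi_x^2\mu)$ have no atoms, that $\nu_{\gamma x}=\gamma_*\nu_x$, and that the quadratic form
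$$H(v,v)=4\|d\psi(v)\|^2$$
is $\Gamma$-invariant. The form $H$ is defined almost everywhere. Put
$$J=\det\left(\frac{nH}{(n-1)^2}\right)^{1/2}.$$
The measure $J\,d\vol$ does not depend on the metric of $W$.

\begin{prop}[\cite{BCG}]
\label{barycenter}
For any field on $W$ we have $|\deg f|\vol X\leq\int_WJ$.
\end{prop}

{\bf Proof.} Let $B_\xi$ be the Busemann function of $\xi\in S$. Since $\nu_x$ has no atoms, $\int B_\xi\,d\nu_x$ is proper and has positive definite Hessian $I-K$, where $K=\int dB_\xi^2\,d\nu_x$ has trace one. Its minimum $F(x)$ is a locally Lipschitz, equivariant function of $x$, so $F$ descends to a map homotopic to $f$. Differentiating $\int dB_\xi(F(x))\,d\nu_x=0$ gives
$$|\langle(I-K)dF(v),v'\rangle|\leq H(v,v)^{1/2}K(v',v')^{1/2}.$$
Hence $|\det dF|\leq(\det H\det K)^{1/2}/\det(I-K)$. By \cite[Appendix B]{BCG}, a positive matrix $K$ of trace one and size $n\geq3$ satisfies $(\det K)^{1/2}/\det(I-K)\leq(\sqrt n/(n-1))^n$. Therefore $|\det dF|\leq J$. \done{barycenter}

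Fields can be combined. Suppose that $a_i$ are Lipschitz functions with $\sum a_i^2=1$ and that $\psi_i$ is a field near the support of $a_i$. Then $\bigoplus a_i\psi_i$ is a field with
\begin{equation}
\label{mixing}
H=4\sum da_i^2+\sum a_i^2H_i.
\end{equation}
Suppose that each $a_i$ is supported in an open set whose components are simply connected. Then $\Gamma$ permutes the lifts of these components freely, so we can attach a visual measure to each lift equivariantly. This makes $H_i=0$ and gives a field with $H=4\sum da_i^2$.

We will use two bounds for $J$. The inequality of the means gives
\begin{equation}
\label{trace}
J\leq\left(\frac{\tr H}{(n-1)^2}\right)^{n/2}.
\end{equation}
If $H=H_0+H_1$ is a sum of non-negative forms with $\tr H_0\leq Cn^2$ and $\rank H_1\leq n/2$ then
\begin{equation}
\label{rank}
J\leq C^n\left(1+n^{-2}\tr H_1\right)^{n/4}.
\end{equation}
To see this, choose an orthonormal basis with $\lceil n/2\rceil$ vectors in $\ker H_1$. Bound the determinant by the product of the diagonal entries, and apply the inequality of the means to the two groups of entries separately.

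\section{Tubes about the branch locus}
\label{tubes}

Throughout this section $n$ is large and $A=\vol\Sigma$. A {\em sheet} is a component of the preimage of $\Sigma$ in $\hn=\tilde M$. A tube of radius $t$ about a sheet has volume $\tau(t)=2\pi(\cosh^{n-1}t-1)/(n-1)$ per unit volume of the sheet.

\subsection{Collars on average}

Two sheets that are close at one point remain within unit distance over a very large region. We exploit this in the manner of a Margulis function; compare \cite{EMM,MO}.

Fix an ordered pair of distinct sheets $(\Sigma_i,\Sigma_j)$. They are a positive distance apart. Give $\Sigma_i$ hyperboloid coordinates $(x_0,x_1,x')$ centered at the point nearest to $\Sigma_j$. If $e,e'$ are orthonormal normals of $\Sigma_j$ then $\sinh^2d(y,\Sigma_j)=\langle y,e\rangle^2+\langle y,e'\rangle^2$. This quadratic form is non-negative and has rank at most two. It has no terms $x_0x_l$ with $l\neq0$, because the center is a minimum. After a rotation we therefore have
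$$\sinh^2d(y,\Sigma_j)=s_0^2+s_1^2,\qquad s_0=\delta_0x_0,\quad s_1=\delta_1x_1,\quad\delta_0>0.$$
Let $v_{ij}$ be the volume of $\{y\in\Sigma_i:d(y,\Sigma_j)\leq1\}$.

\begin{lemma}
\label{box}
If $t\leq\frac12\leq T$ then $\vol\{s_0\leq t,\ |s_1|\leq T\}\leq2T(2t)^{n-4}v_{ij}$.
\end{lemma}

{\bf Proof.} The volume form of $\Sigma_i$ is $dx_1dx'/x_0$, with $x'\in\reals^{n-3}$. The map $(x_1,x')\mapsto(x_1/2T,x'/2t)$ multiplies $x_0$ by at most $1/2t$. It therefore carries our set into $\{s_0,|s_1|\leq\frac12\}$, and it multiplies volume by at least $(2T)^{-1}(2t)^{4-n}$. \done{box}

Let $N_t(x)$ be the number of sheets within distance $t$ of $x$, and let $\kappa(t)$ be the average of $N_t-1$ over $\Sigma$. Summing over the $\pi_1(M)$-orbits of ordered pairs of sheets we have $\sum v_{ij}=\kappa(1)A$.

\begin{lemma}
\label{kappa}
$\kappa(1)\leq C^n$.
\end{lemma}

{\bf Proof.} Let $t$ be small. If a sheet comes within distance $2$ of $x$ then the ball $B(x,4)$ contains the tube of radius $t$ over a unit ball of that sheet. This tube fills at least the fraction $C^{-n}t^2$ of $B(x,4)$. So $N_2(x)$ is at most $C^nt^{-2}$ times the average of $N_t$ over $B(x,4)$. By Jensen's inequality
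$$\int_MN_2^2\leq C^nt^{-4}\int_MN_t^2.$$
For any function $h$, the integral $\int_MN_th$ is the integral of $h$ over the immersed tube of radius $t$ about $\Sigma$. With the triangle inequality this gives
$$\int_MN_2^2\geq\tau(1)A(1+\kappa(1)),\qquad\int_MN_t^2\leq\tau(t)A(1+\kappa(2t)).$$
By Lemma \ref{box}, $\kappa(2t)\leq(Ct)^{n-4}\kappa(1)$. Therefore
$$1+\kappa(1)\leq C^nt^{-4}+C^nt^{n-8}\kappa(1).$$
For a small enough absolute constant $t$ the last coefficient is at most $\frac12$. \done{kappa}

\begin{prop}
\label{collar}
There is a function $q:M\to(0,\frac12]$ such that
\begin{enumerate}
\item $\log q$ is $4$-Lipschitz;
\item a point $y$ of a sheet is at distance at least $q(y)/2$ from every other sheet;
\item $\vol\{y\in\Sigma:q(y)\leq t\}\leq C^nt^{n-6}A$ for all $t>0$.
\end{enumerate}
\end{prop}

{\bf Proof.} For $x\in\hn$ with nearest point $y\in\Sigma_i$ put
$$q_{ij}(x)=s_0(y)\cosh d(y,\Sigma_j)\cosh^2d(x,\Sigma_i),$$
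and let $q=\min(\frac12,\inf q_{ij})$. This is $\pi_1(M)$-invariant. It is positive because the distances between sheets are bounded below. The logarithms of the three factors are Lipschitz with constants $1$, $1$ and $2$, which gives (1). On $\Sigma_i$ we have $q_{ij}\leq\frac12\sinh2d(y,\Sigma_j)$, which gives (2).

For (3) we may assume that $t$ is small. On $\Sigma_i$ we have $q_{ij}\geq s_0\max(1,|s_1|)$. So the part of $\Sigma_i$ where $q_{ij}\leq t$ is covered by the sets $\{s_0\leq2^{-l}t,\ |s_1|\leq2^{l+1}\}$ with $l\geq0$. By Lemma \ref{box} it has volume at most $8(2t)^{n-4}v_{ij}$. Over a point $y$ of this part, the set $\{q_{ij}\leq t\}\subset\hn$ has volume at most $(t/q_{ij}(y))^{n/2}$ per unit volume of $\Sigma_i$. Summing over the dyadic values of $q_{ij}(y)$, we see that $\{q_{ij}\leq t\}$ has volume at most $C^nt^{n-4}v_{ij}$. Lemma \ref{kappa} then gives
$$\vol\{x\in M:q(x)<t\}\leq C^nt^{n-4}A.$$
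By (1) and (2), the tube of radius $t/10$ over $\Sigma\cap\{t/2<q\leq t\}$ is embedded and lies in $\{q<2t\}$. Since $\tau(t/10)\geq ct^2$, a dyadic sum proves (3). \done{collar}

\subsection{Separating nearby sheets}

The point of the next lemma is that the number $64$ does not depend on $n$.

\begin{lemma}
\label{separate}
Let $t\leq c$ and $\ell=t^{5/6}$. Consider a family of affine $(n-2)$-planes in $\reals^n$ such that points of distinct planes lying in $B(0,\frac12)$ are at least $t$ apart. Then on $B=B(0,\ell)$ there are finitely many Lipschitz functions $b_\alpha\geq0$ such that
\begin{enumerate}
\item $\sum b_\alpha^2=1$ and $\sum|\nabla b_\alpha|^2\leq Ct^{-2}$;
\item at most $64$ of them are non-zero at any point;
\item each is supported in a convex open subset of $B$ that meets at most one plane.
\end{enumerate}
\end{lemma}

{\bf Proof.} Let $P$ and $P'$ be planes of the family that meet $B$, with normal $2$-planes $N$ and $N'$. Let $\eta$ be the least distance between a unit vector of $N$ and a unit vector of $N'$. If $\eta>0$, the orthogonal projection $\reals^n\to N\oplus N'$ has least singular value $\eta/\sqrt2$, so $P\cap P'$ contains a point of norm at most $2\ell/\eta$. The planes do not meet in $B(0,\frac12)$, and therefore
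\begin{equation}
\label{common}
\eta\leq4\ell.
\end{equation}

Put $h=t/100$ and $\sigma=h/\ell$. We subdivide $B$ recursively into convex {\em cells}. A cell $W_j$ of depth $j$ comes with a subspace $S_j$. We start with $W_0=B$ and $S_0=0$. If $W_j$ meets at most one plane we stop. Otherwise choose a plane $P_{j+1}$ meeting $W_j$, with normal plane $N_{j+1}$, and put $S_{j+1}=S_j+N_{j+1}$. The orthogonal complement of $S_j$ in $S_{j+1}$ has dimension at most two. Cover it by the open cubes of side $2h$ centered at the points of a grid of mesh $h$. The cells of depth $j+1$ are the intersections of $W_j$ with the preimages of these cubes.

The cubes carry functions whose squares sum to one, with at most four non-zero at a point, and whose squared gradients sum to at most $Ch^{-2}$. Multiplying these along the branches of the recursion gives the $b_\alpha$. The lemma follows once we show that every cell of depth three meets at most one plane.

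Suppose not, so that $P_1,\dots,P_4$ are chosen along some branch. For $j\leq3$ the projection of $W_j$ to $S_j$ has diameter at most $6h$. We claim that
\begin{equation}
\label{new}
\mbox{$N_{j+1}$ contains a unit vector at distance more than $\sigma$ from $S_j$.}
\end{equation}
Otherwise all of $W_j$ lies within $6h+2\ell\sigma<t$ of $P_{j+1}$, and $W_j$ meets no other plane.

By \eqref{common} there is a unit vector $e\in N_1$ within $4\ell$ of $N_2$. We show that $e$ is close to $N_j$ for $j=3,4$. Choose unit vectors $a,a'\in N_j$ within $4\ell$ of $N_1$ and $N_2$ respectively. Both are within $4\ell$ of $S_2$, so \eqref{new} gives $|a\wedge a'|\leq8\ell/\sigma$. Hence there is a unit vector $a_1\in N_1$ that is within $4\ell$ of $a$ and within $C\ell/\sigma$ of $N_2$. By \eqref{new}, and because $N_1$ and $N_2$ have the same dimension, the projection $N_1\to N_2^\perp$ has norm more than $\sigma$. It sends both $e$ and $a_1$ to vectors of length at most $C\ell/\sigma$. So $|e\wedge a_1|\leq C\ell/\sigma^2$.

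Thus $N_j$ has an orthonormal basis $e_j,e_j'$ with $|e_j-e|\leq\rho$, where $\rho=C\ell/\sigma^2$. Note that $\rho\leq Ct^{1/2}$ while $\sigma=t^{1/6}/100$. By \eqref{new} the component of $e_4'$ orthogonal to $N_3$ has length at least $\sigma/2$.

Pick $p_3\in P_3\cap W_2$ and $p_4\in P_4\cap W_2$. Moving $p_3$ along that component by at most $4\ell/\sigma$, we reach a point $p\in P_3$ with $\langle p-p_4,e_4'\rangle=0$. Since $\langle p-p_3,e_3\rangle=0$ and $e\in S_2$,
$$d(p,P_4)=|\langle p-p_4,e_4\rangle|\leq\frac{8\ell\rho}\sigma+6h+2\ell\rho\leq\frac{6t}{100}+Ct^{7/6}<t.$$
Also $|p|\leq Ct^{2/3}$, and $P_3\neq P_4$ by \eqref{new}. This contradicts the hypothesis. \done{separate}

\subsection{Fields where the collar is thin}

We now patch these local partitions together. At the smallest scales we use balls with random radii, a device borrowed from \cite{CKR}, so that few patches overlap at a typical point. That low multiplicity kills volume is the idea behind Gromov's vanishing theorem \cite{Gr}.

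\begin{prop}
\label{thin}
Assume that $M$ has injectivity radius at least $2$. On $\{q<c\}$ there is a random finite family of Lipschitz functions $a_\alpha$ with $\sum a_\alpha^2=1$, each supported in a convex open subset of an embedded ball that meets at most one sheet. There is also a random function $m(x)$, with values in the non-negative integers, such that the form $G=4\sum da_\alpha^2$ has the following properties.
\begin{enumerate}
\item $\tr G\leq C\left(n^2q^{-5/3}+(1+m)q^{-2}\right)$.
\item Where $q\leq e^{-51n}$ we have $G=G_0+G_1$, with $G_0,G_1\geq0$, $\tr G_0\leq C$ and $\rank G_1\leq64(m+2)$.
\item The probability that $m(x)\geq j$ is at most $q(x)^{j/8}$.
\end{enumerate}
\end{prop}

{\bf Proof.} Fix a small dyadic $t$ and put $\ell=(t/100)^{5/6}$. We first work on $\{t/2<q<2t\}$. Choose a maximal $\ell/2$-separated set $p_1,p_2,\dots$ in $M$. Each point is within $\ell/2$ of some $p_i$ and within $\ell$ of at most $6^n$ of them.

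Suppose that $B(p_i,\ell)$ meets our region. In the Klein model centered at $p_i$ the sheets are affine, and on the Euclidean ball of radius $\frac12$ the two metrics agree up to a factor $\frac43$. By Proposition \ref{collar}, Lemma \ref{separate} applies with $t/100$ in place of $t$. It gives functions $b_{i\alpha}$ near the closure of $B(p_i,\ell)$. We will use the products $a_ib_{i\alpha}$, where $\sum a_i^2=1$ and $a_i$ vanishes outside $B(p_i,\ell)$. By \eqref{mixing} the factors $b_{i\alpha}$ contribute at most $Ct^{-2}$ to the trace.

If $t>e^{-50n}$, put $\phi_i=(1-d(\cdot,p_i)/\ell)_+$ and $a_i=\phi_i^n/(\sum_j\phi_j^{2n})^{1/2}$. The sum in the denominator is at least $4^{-n}$. Treating the terms with $\phi_i\geq\frac1{10}$ and $\phi_i<\frac1{10}$ separately, we find
$$\sum|\nabla a_i|^2\leq\frac{n^2}{\ell^2}\cdot\frac{\sum\phi_i^{2n-2}}{\sum\phi_i^{2n}}\leq\frac{100n^2}{\ell^2}\left(1+\left(\frac{24}{100}\right)^n\right).$$
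In this case set $m_t=0$.

If $t\leq e^{-50n}$, choose independent radii $r_i$ uniformly in $[\ell/2,3\ell/4]$. Let $\vartheta_i$ be the function of $d(\cdot,p_i)$ that is $0$ up to $r_i$, is $\pi/2$ beyond $r_i+t$, and is linear in between. Put
$$a_i=\cos\vartheta_i\prod_{j<i}\sin\vartheta_j.$$
At each point some $\vartheta_i$ vanishes, so $\sum a_i^2=1$. Let $m_t(x)$ be the number of $i$ with $0<\vartheta_i(x)<\pi/2$. At most $m_t+1$ of the $a_i$ are non-zero, and $\sum|\nabla a_i|^2\leq\sum|\nabla\vartheta_i|^2\leq Cm_tt^{-2}$. So at most $64(m_t+1)$ of the products $a_ib_{i\alpha}$ are non-zero. This number bounds the rank of their form, since the differential of a Lipschitz function vanishes almost everywhere on its zero set.

Finally combine the scales by \eqref{mixing}, using functions of $\log q$ with bounded gradients. Let $G_0$ be the contribution of these functions. At most two scales occur at a point, and we let $m$ be the sum of their $m_t$. This gives (1) and (2).

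The number $m(x)$ counts at most $2\cdot6^n$ independent events, each of probability at most $4t/\ell\leq Cq^{1/6}$. There are no such events unless $q\leq2e^{-50n}$, and in that case $C6^nq^{1/6}\leq q^{1/8}$. This gives (3). \done{thin}

\subsection{Einstein tubes}

Near a component of local degree $k\geq2$ the cone-metric on $Y$ is locally
$$g=dr^2+\sinh^2r\,d\varphi^2+\cosh^2r\,g_\Sigma,$$
with $\varphi$ measured modulo $\theta=2\pi k$. For a smooth metric $g'$ write
\begin{equation}
\label{Psi}
E=\Ric+(n-1)g',\qquad\Psi=1-\frac{\tr E}{2(n-1)}+n|E|^2,
\end{equation}
where $|E|$ is the operator norm. Put $\epsilon=n^{-1/3}$. In the next lemma volumes are taken per unit volume of the core, and $o(1)$ is uniform in $k$ as $n\to\infty$.

\begin{lemma}
\label{model}
On the tube $T$ of radius $\epsilon/10$ there is a smooth metric $g'$, invariant under the isometries of $g$ and equal to $g$ near $\partial T$, such that $g\leq4g'$, $\vol_{g'}T\leq2\vol_gT$, $|E|=o(1)$ and
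$$\int_T\Psi\,d\vol_{g'}\leq\vol_gT+\frac45\cdot\frac{\theta-2\pi}{n-1}.$$
\end{lemma}

{\bf Proof.} Following \cite{FP} we take
$$g'=\frac{du^2}V+V\,d\varphi^2+u^2g_\Sigma,\qquad V=u^2-1+b(u)u^{3-n},\qquad u\geq u_0.$$
Here $u_0<1$ is defined by $(n-1)u_0-(n-3)/u_0=2/k$. With $\delta=\epsilon^2/500$, the function $b$ equals $b_0=u_0^{n-3}-u_0^{n-1}$ for $u\leq1+\delta$ and decreases to zero on $[1+\delta,1+2\delta]$. We choose it with $|b'|,|b''|\leq C\delta^{-2}$. Then $V(u_0)=0$ and $V'(u_0)=2/k$, so $g'$ is smooth along the core.

The derivative of $(n-1)u-(n-3)/u$ is at least $2(n-2)$ for $u\leq1$. So, with $x=1-1/k\in[\frac12,1)$, we have $1-u_0\leq x/(n-2)$.

On $[1+\delta,1+2\delta]$ the function $u^{3-n}$ is at most $e^{-cn^{1/3}}$. It follows that $0<V'\leq3$ throughout the tube. We identify the two tubes by $\sinh^2r=V(u)$. Then $g'=g$ where $b=0$. The estimate $g\leq4g'$ follows from $V'\leq3$ and $\cosh^2r\leq u^2/u_0^2$.

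The Ricci curvature of $g'$ is $-V'/u-(n-3)(V+1)/u^2$ in the directions of $\Sigma$, and $-V''/2-(n-2)V'/2u$ in the two normal directions. The corresponding eigenvalues of $E$ are
$$-b'u^{2-n}\qquad\mbox{and}\qquad-\tfrac12\left(ub''-(n-4)b'\right)u^{2-n}.$$
Hence $|E|=o(1)$, $\int n|E|^2u^{n-2}du=o(1/n)$ and $\tr E=-(ub)''u^{2-n}$. The volume form of $g'$ is $u^{n-2}du\,d\varphi\,d\vol_\Sigma$. Therefore
$$\vol_{g'}T-\vol_gT=\frac{\theta(1-u_0^{n-1})}{n-1}\leq\vol_gT,\qquad\int_T\tr E\,d\vol_{g'}=\theta b_0,$$
and
$$\int_T\Psi\,d\vol_{g'}-\vol_gT=\frac\theta{n-1}\left(1-\frac{u_0^{n-1}+u_0^{n-3}}2+o(1)\right).$$
The bracket is at most $1-u_0^{n-2}+o(1)\leq1-e^{-x}+o(1)$. For $x\geq\frac12$ we have $1-e^{-x}\leq0.79x$, and $\theta x=\theta-2\pi$. \done{model}

\section{Harmonic measure and the Bochner formula}
\label{harmonic}

Let $f:W\to X$ be as in \S\ref{background}, with $n$ large and with a smooth metric on $W$. Garnett \cite{Ga} shows that a foliation of a compact space has a harmonic measure, and that such a measure has positive harmonic densities along the leaves. Applied to $(\tilde W\times S)/\Gamma$ this gives an equivariant family of probability measures
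$$d\nu_x=P(x,\xi)\,d\nu_o(\xi)$$
on $S$, with each $P(\cdot,\xi)$ positive and harmonic.

These measures have no atoms. Indeed, the largest mass of an atom of $\nu_x$ is a continuous function on $W$. If its maximum were positive then, by the maximum principle, the atoms attaining it would form a finite $\Gamma$-invariant subset of $S$. No such set exists, because the image of $\Gamma$ is a lattice.

So $\psi=\sqrt P$ is a field, which we call the {\em harmonic field}. Put $\lambda=\log P$, $\varrho=|\nabla\lambda|^2$ and $Z=\nabla\lambda/(n-1)$. Then
$$\Delta\lambda=-\varrho,\qquad J=\det\left(n\int Z\otimes Z\,d\nu_x\right)^{1/2},$$
and Bochner's formula reads
\begin{equation}
\label{bochner}
\tfrac12\Delta\varrho=|\nabla^2\lambda|^2-\langle\nabla\varrho,\nabla\lambda\rangle+\Ric(\nabla\lambda,\nabla\lambda).
\end{equation}

We need the dependence on $n$ in the gradient estimate of Cheng and Yau \cite{CY}.

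\begin{lemma}
\label{gradient}
If $\Ric\geq-n$ on the unit ball about $x$ then $|Z(x)|\leq C$.
\end{lemma}

{\bf Proof.} Laplacian comparison gives a cutoff $\eta$ on the ball with $\eta(x)=1$, $|\nabla\eta|\leq C$ and $\Delta\eta\geq-Cn$ in the barrier sense. At a maximum of $\eta^2\varrho$, the formula \eqref{bochner} and the bound $|\nabla^2\lambda|^2\geq\varrho^2/n$ give
$$\eta^2\varrho/n\leq2|\nabla\eta|\,\eta\sqrt\varrho+3|\nabla\eta|^2-\eta\Delta\eta+n.$$
Hence $\eta^2\varrho\leq Cn^2$. \done{gradient}

Define a function on $W$ by
$$\cB=\int\left(|Z|^n+|Z|^{n-4}\frac{\Ric(Z,Z)}{n-1}\right)d\nu_x.$$
The next proposition is a weighted, localized form of an integration by parts used by Ledrappier and Wang \cite{LW}.

\begin{prop}
\label{parts}
For any Lipschitz function $\chi\geq0$ on $W$,
$$\int_W\chi^2\cB\leq\int_W\int\left(|\nabla\chi|^2|Z|^{n-2}+\chi|\nabla\chi||Z|^{n-1}\right)d\nu_x.$$
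\end{prop}

{\bf Proof.} Write $[\,\cdot\,]$ for $\int_W\int\cdot\;d\nu_x$. If $F_\xi$ is an equivariant family of vector fields then $\int F_\xi\,d\nu_x$ is a vector field on $W$. Integrating its divergence gives
$$[\operatorname{div}F+\langle\nabla\lambda,F\rangle]=0.$$
Put $p=n/2-2$. The choice $F=\chi^2\varrho^{p+1}\nabla\lambda$ gives
\begin{equation}
\label{cross}
(p+1)\left[\chi^2\varrho^p\langle\nabla\varrho,\nabla\lambda\rangle\right]=-2\left[\chi\varrho^{p+1}\langle\nabla\chi,\nabla\lambda\rangle\right].
\end{equation}
The choice $F=\frac12\chi^2\varrho^p\nabla\varrho$ gives
\begin{align*}
\left[\tfrac12\chi^2\varrho^p\left(\Delta\varrho+\langle\nabla\varrho,\nabla\lambda\rangle\right)\right]
&=-\left[\tfrac p2\chi^2\varrho^{p-1}|\nabla\varrho|^2+\chi\varrho^p\langle\nabla\chi,\nabla\varrho\rangle\right]\\
&\leq\frac1{2p}\left[\varrho^{p+1}|\nabla\chi|^2\right].
\end{align*}
Let $\lambda_{11}$ be the second derivative of $\lambda$ in the direction of its gradient. Then
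$$|\nabla^2\lambda|^2\geq\frac{(\varrho+\lambda_{11})^2}{n-1}\geq\frac{\varrho^2+\langle\nabla\varrho,\nabla\lambda\rangle}{n-1}.$$
Substitute this and \eqref{bochner} into the left side above. The terms containing $\langle\nabla\varrho,\nabla\lambda\rangle$ have total coefficient $\frac1{n-1}-\frac12$, and we estimate them by \eqref{cross}. Dividing by $(n-1)^{n-1}$ gives the result. \done{parts}

It is important that only the trace of $E$ appears to first order in the next lemma. The traceless part is absorbed by the determinant.

\begin{lemma}
\label{pointwise}
Let $E$ and $\Psi$ be as in \eqref{Psi}. Where $|E|\leq c$, the harmonic field satisfies $J\leq\Psi+\frac n2\cB$.
\end{lemma}

{\bf Proof.} Put $e=E/(n-1)$, let $e^\circ$ be its traceless part, and let $\Lambda=\exp e^\circ$. Since $\det\Lambda=1$, the inequality of the means and Jensen's inequality give
$$J\leq\left(\int\Lambda(Z,Z)\,d\nu_x\right)^{n/2}\leq\int\Lambda(Z,Z)^{n/2}d\nu_x.$$
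Write $Z=sv$ with $|v|=1$, and put $a=\Lambda(v,v)^{n/2}$ and $b=1-e(v,v)$. It suffices to show that $as^n-\frac n2(s^n-bs^{n-2})\leq\Psi$ for all $s\geq0$. The maximum of the left side is
$$b^{n/2}\left(1-\frac{2(a-1)}{n-2}\right)^{-(n-2)/2}.$$
Up to errors of at most $C|E|^2$, we have $a=1+\frac n2e^\circ(v,v)$ and $b^{n/2}=1-\frac n2e(v,v)$, and the second factor is $a$. So the maximum is at most $1-\frac12\tr e+C|E|^2\leq\Psi$. \done{pointwise}

\section{Volumes of branched covers}
\label{volumes}

\begin{theorem}
\label{volume}
There is an $n_0$ with the following property. If $n\geq n_0$, the cover $Y\to M$ is balanced, and $f$ is a map from $Y$ to a closed oriented hyperbolic $n$-manifold $X$, then
$$|\deg f|\vol X\leq\vol Y+\frac9{10}L(Y).$$
\end{theorem}

{\bf Proof.} We may assume that $\deg f\neq0$. By residual finiteness $M$ has a finite cover of injectivity radius at least $2$. Pulling $Y$ back to it multiplies both sides of the inequality by the same number and does not change the set of weights. So we assume that $M$ itself has this property. The manifold $Y$ may now be disconnected, in which case we construct fields on each component and add the inequalities.

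Let $R\subset Y$ be the set where the local degree $k$ is at least $2$, and let $w=\max w_i$. Over a point of the $i$th component of $\Sigma$ the local degrees of the points of $R$ sum to $w_i$. Since $k-1\geq k/2$,
\begin{equation}
\label{Llower}
L(Y)\geq\frac{\pi}{n-1}\,n^{-n/20}wA.
\end{equation}
We regard $q$ as a function on $Y$ and measure distances in the cone-metric $g$.

\medskip
{\em The field.} By Proposition \ref{collar} the tubes of radius $\epsilon/10$ over $R\cap\{q>\epsilon\}$ are embedded and meet $\pi^{-1}(\Sigma)$ only in their cores. Let $g'$ be the metric of Lemma \ref{model} on these tubes and $g$ elsewhere. Let $\zeta$ be the distance to the set
$$\{x:d(x,R)\leq1,\ q(x)\leq2\epsilon\}.$$
Then $g'$ is smooth where $\zeta>0$. Choose a smooth metric on $Y$ that equals $g'$ where $\zeta\geq1$, and take its harmonic field. Since $g\leq4g'$, the function $\zeta$ is $2$-Lipschitz for $g'$. So Lemma \ref{gradient} shows that $|Z|\leq C$ where $\zeta\geq4$.

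Where $\zeta<7$ we have $q\leq C\epsilon$, so the functions of Proposition \ref{thin} are defined. If a convex set meets at most one sheet then each component of its preimage in $Y$ is contractible. By \S\ref{background} these functions therefore give a field with form $\pi^*G$. Combine the two fields by \eqref{mixing}, using this one where $\zeta\leq5$ and the harmonic field where $\zeta\geq6$. We will estimate the expected value of $\int_YJ$.

We first bound some volumes. A point with $\zeta\leq6$ and $q\leq t$ is joined to $R$ by a minimizing normal geodesic of length at most $7$, which ends at a point where $q\leq Ct$. Proposition \ref{collar} and Lemma \ref{model} therefore give, for both $g$ and $g'$,
\begin{equation}
\label{small}
\vol\{\zeta\leq6,\ q\leq t\}\leq C^nt^{n-6}wA.
\end{equation}

\medskip
{\em The region $\zeta\geq6$.} Apply Proposition \ref{parts} to a cutoff $\chi$ that is $0$ for $\zeta\leq4$ and $1$ for $\zeta\geq5$. On $\{4\leq\zeta\leq6\}$ all the integrands are bounded by $C^n$. So by \eqref{small}
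$$\int_{\zeta\geq6}\cB\leq C^n\epsilon^{n-6}wA.$$
We have $\Psi=1$ outside the tubes and $\Psi>0$ inside them. Lemmas \ref{pointwise} and \ref{model} now give
\begin{equation}
\label{good}
\int_{\zeta\geq6}J\leq\vol Y+\frac45L(Y)+C^n\epsilon^{n-6}wA.
\end{equation}

\medskip
{\em The region $\zeta<6$.} We compute with $g$ where $\zeta\leq5$ and with $g'$ where $\zeta>5$. In both cases $H$ is the sum of a form of trace at most $Cn^2$ and a multiple of $\pi^*G$ with coefficient at most one. Passing from $g$ to $g'$ multiplies the trace of $\pi^*G$ by at most $4$. By \eqref{trace} and Proposition \ref{thin}(1),
\begin{equation}
\label{crude}
J\leq C^n\left(q^{-5n/6}+(1+m)^{n/2}(nq)^{-n}\right).
\end{equation}
If $q\leq e^{-51n}$ and $m<n/200$ then $\rank G_1\leq n/2$, and \eqref{rank} gives the much better bound
\begin{equation}
\label{better}
J\leq C^nq^{-n/2}.
\end{equation}
Recall that $m=0$ unless $q\leq2e^{-50n}$. For such $q$, Proposition \ref{thin}(3) bounds the expectation of $(1+m)^{n/2}$ over the event $m\geq j$ by
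$$\sum_{i\geq j}e^{ni/2}q^{i/8}\leq2q^{j/10}.$$
Use this in \eqref{crude} with $j=0$. When $q\leq e^{-51n}$ use it instead with $j=\lceil n/200\rceil$, together with \eqref{better}. We find that the expected value of $J$ is at most
$$C^n\left(q^{-5n/6}+(nq)^{-n}\right)\ \mbox{ if }q>e^{-51n},\qquad C^nq^{-n+n/2000}\ \mbox{ if }q\leq e^{-51n}.$$
Multiply by \eqref{small} and sum over the dyadic values of $q\leq C\epsilon$. The expected value of $\int_{\zeta<6}J$ is then at most
\begin{equation}
\label{bad}
C^n\left(\epsilon^{n/6-6}+n^{-n}e^{306n}+e^{-51n(n/2000-6)}\right)wA\leq C^nn^{-n/18}wA.
\end{equation}

\medskip
Choose the random radii so that the integral is no larger than its expected value. By \eqref{Llower}, the error terms in \eqref{good} and \eqref{bad} total at most $C^nn^{-n/180}L(Y)$. For large $n$ this is less than $L(Y)/10$, and Proposition \ref{barycenter} completes the proof. \done{volume}

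The main theorem is now immediate.

\begin{theorem}
\label{main}
There is an $n_0$ such that if $n\geq n_0$ is even and $Y\to M$ is balanced then $Y$ is not homotopy equivalent to a closed hyperbolic manifold.
\end{theorem}

{\bf Proof.} Suppose that $Y$ is homotopy equivalent to a closed hyperbolic manifold $X$. Then $\chi(X)=\chi(Y)$, so $\vol X=\vol Y+L(Y)$ by Lemma \ref{GB}. Since $L(Y)>0$ this contradicts Theorem \ref{volume}. \done{main}

For a regular cover we can run the comparison in the other direction, from the hypothetical hyperbolic structure down to $M$. Discreteness then provides the collar.

\begin{theorem}
\label{regular}
If $n\geq4$ is even and $Y\to M$ is regular, with local degree at least $140$ over each component of $\Sigma$, then $Y$ is not homotopy equivalent to a closed hyperbolic manifold.
\end{theorem}

{\bf Proof.} Suppose that $Y$ is homotopy equivalent to a closed hyperbolic manifold $X$. Let $\Gamma$ be the group of all lifts of deck transformations to $\tilde Y$. By Mostow rigidity the action of $\pi_1(Y)$ on $\hn=\tilde X$ extends to a proper, cocompact, isometric action of $\Gamma$.

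The cone-metric on $\tilde Y$ is CAT($-1$) \cite{GT}, and its ideal boundary is equivariantly homeomorphic to that of $\hn$. A non-trivial finite subgroup of $\Gamma$ fixes a point of $\tilde Y$. It therefore consists of rotations about one component of the singular set, and each of its non-trivial elements fixes exactly the same $(n-3)$-sphere at infinity. So it acts faithfully on $\hn$ by rotations about an axis of codimension two. Since point stabilizers are finite, distinct axes are disjoint.

It follows that $O=\hn/\Gamma$ is an orbifold whose singular set is a submanifold of codimension two, with cone angles $\theta_j=2\pi/k_j$ and $k_j\geq140$. Both $\tilde Y$ and $\hn$ are universal spaces for proper actions of $\Gamma$. Hence the underlying space of $O$ is homotopy equivalent to $M$, and Lemma \ref{GB} gives
\begin{equation}
\label{orbifold}
\vol M=\vol O-\sum_j(k_j-1)\frac{\theta_j\vol R_j}{n-1}.
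\end{equation}

\medskip
{\em Collars.} Consider two axes at distance $\delta>0$, with angles $\theta$ and $\theta'$. Their normal planes span a Lorentzian subspace of $\reals^{n,1}$ of dimension at most four. So the two rotations generate a non-elementary Kleinian group, in which their axes have complex distance $\delta+i\alpha$ for some $\alpha$. J\o rgensen's inequality \cite{Jo} becomes
$$4\sin^2\tfrac\theta2+4\sin^2\tfrac\theta2\,\sin^2\tfrac{\theta'}2\,|\sinh(\delta+i\alpha)|^2\geq1.$$
Therefore $\cosh\delta\geq0.49/(\sin\frac\theta2\sin\frac{\theta'}2)$. Put $u_j=1/(5.3\tan\frac{\theta_j}2)$. Since $\cosh(r+r')\leq2\cosh r\cosh r'$, the tubes $\cosh r\leq u_j$ about the $R_j$ are embedded and disjoint.

\medskip
{\em The field.} The kernel of $\Gamma\to\pi_1(M)$ contains all the rotations. Fix $o\in\hn$. For $\gamma\in\pi_1(M)$ let $d_\gamma(x)$ be the distance from $x$ to the orbit of $o$ under the preimage of $\gamma$ in $\Gamma$. Given $s>n-1$ and $T>0$, let $\psi_x$ be the unit vector in $\ell^2(\pi_1(M))$ proportional to $\exp(-\frac s2\max(T,d_\gamma(x)))$. Attach to $\gamma$ the $\gamma$-translate of a fixed visual measure on $\partial\tilde M$. This is a field for the map $X\simeq Y\to M$, and it is equivariant for all of $\Gamma$. Proposition \ref{barycenter} gives $\vol M\leq\int_OJ$. Moreover
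$$H\leq s^2\sum_{d_\gamma>T}\psi_x(\gamma)^2\,v_\gamma\otimes v_\gamma,$$
where $v_\gamma$ is the unit vector pointing from $x$ to the nearest point $z$ of the orbit. In particular $J\leq(s/(n-1))^n$.

Suppose that $x$ is at distance $r$ from an axis of angle $\theta$. The orbit is invariant under the rotation about this axis, so the angular coordinates of $x$ and $z$ differ by at most $\theta/2$. Write $z=x\cosh d_\gamma+v\sinh d_\gamma$ with $v=v_\gamma$, and project to the normal plane of the axis. For $d_\gamma>T$ this gives
$$|v_\varphi|\leq\tan\tfrac\theta2\,\left(\coth T\sinh r+v_r\cosh r\right).$$
Let $a^2/n$ and $b^2/n$ be the sums of $\psi_x(\gamma)^2v_r^2$ and $\psi_x(\gamma)^2v_\varphi^2$ over these $\gamma$. Then $b\leq\tan\frac\theta2\,(\sqrt n\coth T\sinh r+a\cosh r)$. Bounding the determinant by its diagonal entries, we get
$$\left(\frac{n-1}s\right)^nJ\leq ab\left(\frac{n-a^2-b^2}{n-2}\right)^{(n-2)/2}\leq ab\,e^{1-a^2/2}.$$
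We have $ae^{-a^2/2}\leq e^{-1/2}$ and $a^2e^{-a^2/2}\leq2/e$. Letting $s\to n-1$ and $T\to\infty$, we conclude that $\vol M\leq\int_OJ_0$, where $J_0=1$ outside the tubes and
$$J_0=\min\left(1,\ \tan\tfrac{\theta_j}2\left(\sqrt{en}\,\sinh r+2\cosh r\right)\right)$$
on the $j$th tube.

\medskip
{\em The loss of volume.} For $1\leq u\leq u_j$ consider the tube $n\sinh^2r\leq4(u^2-1)$ about $R_j$. On it $\cosh r\leq u$, and $J_0\leq u/u_j$ because $2\sqrt e+2<5.3$. In units of $\theta_j\vol R_j/(n-1)$ its volume is
$$\left(1+\frac{4(u^2-1)}n\right)^{(n-1)/2}-1\geq u^3-1,$$
since the left side increases with $n$. In the same units the integral of $1-J_0$ over the $j$th tube is therefore at least
$$\frac1{u_j}\int_1^{u_j}(u^3-1)\,du\geq\frac{u_j^3}4-1.$$
For $k_j\geq140$ we have $u_j\geq k_j/16.7$, and so $u_j^3/4>k_j$. This contradicts \eqref{orbifold}. \done{regular}

\begin{thebibliography}{EMM}

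\bibitem[Ag]{Ag} I. Agol. Volume change under drilling. {\em Geom. Topol.} 6 (2002), 905--916.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. {\em Geom. Funct. Anal.} 5 (1995), 731--799.

\bibitem[Br]{Br} M. Bridgeman. Bounds on volume increase under Dehn drilling operations. {\em Proc. London Math. Soc.} 77 (1998), 415--436.

\bibitem[CKR]{CKR} G. Calinescu, H. Karloff and Y. Rabani. Approximation algorithms for the 0-extension problem. {\em SIAM J. Comput.} 34 (2005), 358--372.

\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau. Differential equations on Riemannian manifolds and their geometric applications. {\em Comm. Pure Appl. Math.} 28 (1975), 333--354.

\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. {\em Ann. of Math.} 147 (1998), 93--141.

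\bibitem[FP]{FP} J. Fine and B. Premoselli. Examples of compact Einstein four-manifolds with negative curvature. {\em J. Amer. Math. Soc.} 33 (2020), 991--1038.

\bibitem[Ga]{Ga} L. Garnett. Foliations, the ergodic theorem and Brownian motion. {\em J. Funct. Anal.} 51 (1983), 285--311.

\bibitem[Gr]{Gr} M. Gromov. Volume and bounded cohomology. {\em Publ. Math. IH\'ES} 56 (1982), 5--99.

\bibitem[GT]{GT} M. Gromov and W. Thurston. Pinching constants for hyperbolic manifolds. {\em Invent. Math.} 89 (1987), 1--12.

\bibitem[Ha]{Ha} U. Hamenst\"adt. The geometry of branched coverings of hyperbolic manifolds. arXiv:2605.01027.

\bibitem[HJ]{HJ} U. Hamenst\"adt and F. J\"ackel. Negatively curved Einstein metrics on Gromov--Thurston manifolds. arXiv:2411.12956.

\bibitem[Jo]{Jo} T. J\o rgensen. On discrete groups of M\"obius transformations. {\em Amer. J. Math.} 98 (1976), 739--749.

\bibitem[LW]{LW} F. Ledrappier and X. Wang. An integral formula for the volume entropy with applications to rigidity. {\em J. Differential Geom.} 85 (2010), 461--477.

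\bibitem[MO]{MO} A. Mohammadi and H. Oh. Isolations of geodesic planes in the frame bundle of a hyperbolic 3-manifold. {\em Compos. Math.} 159 (2023), 488--529.

\end{thebibliography}

\end{document}
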